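# Dvoretzky's theorem with exponent k/2, and the sharp constant in its isomorphic form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m=n/k$ be larger than a universal constant. We prove that every convex body in $\mathbb R^n$ has, through any given interior point, a $k$-dimensional section within a factor $d$ of a Euclidean ball, where
$$1-d^{-2}=\big(m^{-1}\log^8 m\big)^{2/k}.$$
For $d=1+\varepsilon$, this lowers the exponent of $1/\varepsilon$ in Dvoretzky's theorem from $(k+1)/2$, due to Klartag and Moshe, to $k/2$. For $\log n\ll k\ll n$, it shows that the optimal distortion in the Milman–Schechtman theorem is $(1+o(1))\sqrt{k/(2\log(n/k))}$. The main new tool is a concentration inequality in which rotational symmetry gains half a derivative over ordinary Gaussian concentration.

## 1. Introduction

Throughout, convex bodies contain the origin in their interior, and $B_E$ is the Euclidean unit ball of a subspace $E$. Let $D(n,k)$ be the least $d$ such that every convex body $K\subset\mathbb R^n$ admits a $k$-dimensional linear subspace $E$ and $r>0$ with
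$$rB_E\subset K\cap E\subset d\,rB_E. \tag{1}$$
Dvoretzky's theorem [3] says that $D(n,k)\to1$ for fixed $k$. The quantitative problem is to determine $D(n,k)$.

### Previous results

Milman's proof [9] applies concentration of measure to a uniformly random subspace. Valettas [14] characterized the convex functions for which Gaussian concentration is tight. He deduced that, for uniformly random subspaces, the classical dependence on $\varepsilon$ cannot be improved in general. For symmetric bodies, Paouris and Valettas [12] showed that $n\ge\exp(Ck\varepsilon^{-1}\log(1/\varepsilon))$ gives distortion $1+\varepsilon$.

Klartag and Moshe [7] recently obtained the first polynomial bound. For $0<\varepsilon<1/2$, they proved that $D(n,k)\le1+\varepsilon$ whenever
$$n\ge (C/\varepsilon)^{(k+1)/2}\log(1/\varepsilon). \tag{2}$$
The cube shows that $n\ge q_\varepsilon^{k-1}$ is necessary, where
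$$q_\varepsilon=\frac{1+\varepsilon}{\sqrt{\varepsilon(2+\varepsilon)}}.$$
They also proved that for fixed $\varepsilon<1/2$ and $k\to\infty$, the dimension required for ellipsoidal sections is $q_\varepsilon^{k+o(k)}$.

For the cube, their random embedding has rows uniformly distributed in a ball, and this choice produces the exponent $(k+1)/2$. Rows on the sphere do better [5]. Klartag and Moshe leave open how to extend the sphere construction to general bodies, and whether the exponent $(k-1)/2$ is attainable for $k\ge3$. For $k=2$ it is, by a topological argument of Gromov (see [10]).

For $k\ge\log n$, Milman and Schechtman [11] proved that every $n$-dimensional normed space has a $k$-dimensional subspace within distance $C\sqrt{k/\log(1+n/k)}$ of $\ell_2^k$. This is optimal up to the constant. See [4, 8] for non-symmetric versions.

### New results

**Theorem 1.** There is a universal constant $m_0$ such that, if $k\ge2$ and $m=n/k\ge m_0$, then
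$$\left(\frac{c}{m\log^2m}\right)^{2/(k-1)}\le\ 1-D(n,k)^{-2}\ \le\left(\frac{\log^8m}{m}\right)^{2/k}.$$
The lower bound holds for the cube, even if $rB_E$ in (1) is replaced by an arbitrary centered ellipsoid.

The upper bound is the new part. The lower bound follows from standard arguments, which we include.

**Corollary 2.** For every $k\ge2$ and $\varepsilon>0$, we have $D(n,k)\le1+\varepsilon$ whenever $n\ge Ck\,q_\varepsilon^k\log^8(eq_\varepsilon^k)$. In particular, for $\varepsilon<1/2$ it suffices that
$$n\ge(C/\varepsilon)^{k/2}\log^8(1/\varepsilon).$$

For example, $D(n,3)-1\le Cn^{-2/3}\log^{16/3}n$, whereas (2) gives $Cn^{-1/2}\log^{1/2}n$.

**Corollary 3.** If $k\to\infty$ and $n/k\to\infty$, at arbitrary rates, then
$$-\log\big(1-D(n,k)^{-2}\big)=(2+o(1))\frac{\log(n/k)}{k}.$$
If also $k/\log n\to\infty$, then
$$D(n,k)=(1+o(1))\sqrt{\frac{k}{2\log(n/k)}}.$$
The same formulas hold for the Banach–Mazur version of the problem for normed spaces. In this sense $\ell_\infty^n$ is asymptotically extremal throughout this range.

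Corollary 2 closes half of the gap between the exponents $(k+1)/2$ and $(k-1)/2$. We do not settle whether $(k-1)/2$ is attainable.

### Method

Let $\|\cdot\|$ be the gauge of $K$. We construct a random matrix $A$ for which the measure $\|A\theta\|^p\,d\theta$, with $p$ large, charges every spherical cap of a suitable radius. This forces $\|A\theta\|$ to be nearly constant (Section 3).

For distortions at most 2, we take $A$ to be a smoothed *metric projection* of a Gaussian matrix onto a ball of the operator norm (Section 5). For the cube, metric projection moves each long row onto a sphere, so this is a general version of the sphere construction. Projections of Gaussian vectors onto convex sets have been used for other purposes by Chatterjee [2] and Rothvoss [13].

Ordinary Gaussian concentration for this model does not improve (2). The gain comes from symmetry: the degree-$j$ spherical harmonics of the random measure have Hermite degree at least $j$. They are therefore superconcentrated by a factor of $j$ (Section 4).

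For distortions above 2, we use a variant of the Brunn–Minkowski argument of [7] (Section 6). There we replace the union bound by an averaging argument, so that only powers of $\log(n/k)$ are lost.

## 2. Notation and parameters

The letters $c,C$ denote positive universal constants, and $\asymp$ denotes equality up to such constants. We write $|\cdot|$ for the Euclidean and Hilbert–Schmidt norms. Let $\sigma$ be the uniform probability measure on $S^{k-1}$. Let $\mathcal C(u,a)$ be the cap with center $u$ and geodesic radius $a$, and let $\sigma(a)$ be its measure.

For $0<a\le\pi/2$, the sphere has a geodesic $a$-net with at most $(4/a)^k$ points. We use the standard estimates
$$(a/4)^k\le\sigma(a)\le\tfrac12\sin^{k-1}a,\qquad 
\sigma(a)\asymp\frac{\sin^{k-1}a}{\sqrt k\cos a}\quad\text{if }\cos a\ge(2k)^{-1/2}. \tag{3}$$
The last one follows by comparing the density of $\theta_1$ with the derivative of $t^{-1}(1-t^2)^{(k-1)/2}$.

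Put $\Lambda=\log m$, which is always assumed sufficiently large. Define $\alpha\in(0,\pi/2)$ and four further parameters by
$$\sin^k\alpha=\frac{\Lambda^8}{m},\quad s=\cos\alpha,\quad \Delta=\frac{\sin\alpha}{\sqrt{k\Lambda}},\quad p=\frac{\Lambda^2}{\Delta^2}=\frac{k\Lambda^3}{\sin^2\alpha},\quad \eta=\frac{\sin^2\alpha}{40\Lambda}.$$
The upper bound in Theorem 1 is (1) with $d=1/s$.

Since $\Lambda\le-k\log(1-s^2)\le2\Lambda$, we have
$$ks^2\le2\Lambda;\qquad k\le8\Lambda\ \text{ if }s\ge\tfrac12;\qquad ks^2\ge\tfrac34\Lambda\ \text{ if }s\le\tfrac12. \tag{4}$$
In either case $\Delta/s\le2\Lambda^{-1/2}$. Hence, for $a\in[\alpha-4\Delta,\alpha]$,
$$\sin a\ge\tfrac12\sin\alpha,\qquad s\le\cos a\le\sqrt2\,s\le2\sqrt{\Lambda/k}. \tag{5}$$
It follows that $\log(\sin\alpha/\sin a)\le4\Delta\cot a\le16/k$. So (3) gives, for these $a$,
$$\sigma(a)\asymp\sigma(\alpha),\qquad \sigma(a)\ge\frac{c\Lambda^{15/2}}{m\sin\alpha}\ge e^{-\Lambda}. \tag{6}$$

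By approximation and compactness of the Grassmannian, we may assume that the gauge $\|\cdot\|$ is smooth away from the origin. Then $\|\cdot\|^p$ is convex and $C^2$. The gauge need not be even.

## 3. From mass on caps to round sections

Let $f:\mathbb R^k\to[0,\infty)$ be convex, positively homogeneous and not identically zero. Let $\nu_f$ be the probability measure proportional to $f^p\,d\sigma$. Call $f$ **spread** if
$$\nu_f\big(\mathcal C(u,\alpha-2\Delta)\big)\ge e^{-2\Lambda}\qquad\text{for all }u\in S^{k-1}.$$

**Lemma 4.** Suppose that $f$ is spread and $\max_{S^{k-1}}f=1$. Then:

(a) every cap of radius $\alpha$ contains a point where $f\ge1-\eta$;

(b) $\min_{S^{k-1}}f\ge s/(1-9\eta)$.

*Proof.* The function $f$ is the support function of a compact convex subset of the unit ball that contains a unit vector $\theta_0$. Thus $f\ge1-\eta/2$ on $\mathcal C(\theta_0,\sqrt\eta)$. By (3),
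$$\nu_f\{f<1-\eta\}\le e^{-p\eta/2}(4/\sqrt\eta)^k\le\exp\Big(-\frac{k\Lambda^2}{80}+Ck\log\Lambda+\Lambda\Big)\le e^{-\Lambda^2/50}. \tag{7}$$
This proves (a).

For (b), put $a=\alpha-2\Delta$ and $b=\alpha-\Delta$. By (5),
$$\cos b-s\ge\tfrac12\Delta\sin\alpha\ge10\eta\cos b.$$
Hence $(1-\eta)\cos b\ge s/(1-9\eta)$. Suppose, for a contradiction, that $f(u)<(1-\eta)\cos b$ for some unit vector $u$.

Set $\beta=\sin\Delta/\sin b\le1/2$ and $\ell=\sin a/\sin b\le1$. The identity $e^{ia}=\beta+\ell e^{ib}$ gives
$$1-2\beta\cos a+\beta^2=\ell^2,\qquad 1-\beta\cos b=\ell+1-\cos\Delta\ge\ell(2-\cos\Delta).$$
Let $S=\mathcal C(u,a)\cap\{f\ge1-\eta\}$. For $\theta\in S$,
$$|\theta-\beta u|\le\ell,\qquad f(\theta-\beta u)\ge f(\theta)-\beta f(u)\ge(1-\beta\cos b)f(\theta).$$
The map $T\theta=(\theta-\beta u)/|\theta-\beta u|$ is a diffeomorphism of the sphere. On $S$ it satisfies
$$f(T\theta)\ge(2-\cos\Delta)f(\theta)\ge e^{\Delta^2/5}f(\theta),$$
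and its Jacobian there is $(1-\beta\langle\theta,u\rangle)/|\theta-\beta u|^k\ge1/2$. Therefore
$$1\ge\nu_f(TS)\ge\tfrac12e^{\Lambda^2/5}\nu_f(S).$$
Together with (7), this gives $\nu_f(\mathcal C(u,a))\le3e^{-\Lambda^2/50}$, contradicting the assumption that $f$ is spread. ∎

Write $s_{\min}(A)$ and $s_{\max}(A)$ for the extreme singular values of $A$. To prove the upper bound in Theorem 1, it suffices to find $A:\mathbb R^k\to\mathbb R^n$ such that
$$\theta\mapsto\|A\theta\|\ \text{ is spread},\qquad s_{\min}(A)\ge(1-9\eta)s_{\max}(A). \tag{8}$$
Indeed, $A$ is then injective. By Lemma 4(b), the ratio of the maximum to the minimum of $\|x\|/|x|$ on its range is at most $1/s$.

## 4. Concentration for equivariant random measures

This section does not use the parameters of Section 2. Let $G$ be a standard Gaussian $N\times k$ matrix, with $k\ge2$. Let $w:\mathbb R^{N\times k}\times S^{k-1}\to[0,\infty)$ be continuous and bounded by a polynomial in the norm of its first argument. For bounded Borel functions $\varphi$, put
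$$F_\varphi(X)=\int\varphi(\theta)w(X,\theta)\,d\sigma(\theta).$$
We make two assumptions.

* **(E)** $w(XU,\theta)=w(X,U\theta)$ for all $U\in O(k)$.
* **(G)** Each $F_\varphi$ is $C^1$, and $|\nabla F_\varphi|^2\le F_{\varphi^2}$.

By (E), the number $W=\mathbb E\,w(G,\theta)$ does not depend on $\theta$. We assume $W>0$.

For the indicator of a cap of radius $a$, the Poincaré inequality and (G) give variance at most $W\sigma(a)$. The next proposition gains a factor of $a$, up to logarithms.

**Proposition 5.** Let $0<\delta<a\le\pi/2$, and suppose that $\sigma(a)\le\kappa\,\sigma(a-\delta)$. Let $\mathcal N$ be a finite $\delta$-net, and let $L\ge1$. Then
$$\Big|\int_{\mathcal C(v,a)}w(G,\theta)\,d\sigma(\theta)-W\sigma(a)\Big|<\tfrac12W\sigma(a)\qquad\text{for all }v\in\mathcal N,$$
except with probability at most
$$|\mathcal N|\left[\frac{e^{-L}}a+2\exp\Big(-\frac{cW\sigma(a)}{\kappa\,aL\log(5/a)}\Big)\right].$$

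Let $\mathcal P_j$ be the space of restrictions to $S^{k-1}$ of polynomials of degree at most $j$. The first lemma is the source of the gain.

**Lemma 6.** If $\varphi\perp\mathcal P_j$ in $L^2(\sigma)$, then $\mathbb E[P(G)F_\varphi(G)]=0$ for every polynomial $P$ of degree at most $j$.

*Proof.* Put $g_P(\theta)=\mathbb E[P(G)w(G,\theta)]$. By (E) and the rotation invariance of $G$,
$$g_P(U\theta)=\mathbb E[P(GU^{T})w(G,\theta)]. \tag{9}$$
Thus $V=\{g_P:\deg P\le j\}$ is a finite-dimensional $O(k)$-invariant space of continuous functions. It is therefore a direct sum of some of the spaces $\mathcal H_l$ of spherical harmonics.

Take $\theta=e_1$ in (9), and let $U$ be the rotation through angle $t$ in the first coordinate plane. This shows that every $g\in V$ restricts on that great circle to a trigonometric polynomial of degree at most $j$. Since $\operatorname{Re}(\theta_1+i\theta_2)^l\in\mathcal H_l$, only $l\le j$ can occur. Hence $g_P\in\mathcal P_j$, and $\mathbb E[PF_\varphi]=\int\varphi g_P\,d\sigma=0$. ∎

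The second lemma is a standard inequality of Marcinkiewicz–Zygmund type.

**Lemma 7.** Let $\mu$ be a positive measure with $\mu(\mathcal C(u,b))\le H\sigma(b)$ for all $u$. If $jb\le1/2$, then $|\int\psi\,d\mu|\le2H\|\psi\|_{L^1(\sigma)}$ for all $\psi\in\mathcal P_j$.

*Proof.* Let $T$ be the operator of averaging over caps of radius $b$. It preserves $\mathcal P_j$, and Fubini's theorem gives $|\int T\psi\,d\mu|\le H\|\psi\|_1$.

For a uniformly random orthonormal pair $(\theta,\xi)$, the process $q(t)=\psi(\theta\cos t+\xi\sin t)$ is a stationary trigonometric polynomial of degree at most $j$. Bernstein's inequality in $L^1$ of the circle gives $\mathbb E|q'(t)|\le j\|\psi\|_1$. Consequently
$$\|\psi-T\psi\|_1\le\sup_{0\le t\le b}\mathbb E|q(t)-q(0)|\le\tfrac12\|\psi\|_1.$$
So $T$ is invertible on $\mathcal P_j$, with $\|T^{-1}\psi\|_1\le2\|\psi\|_1$. The claim follows. ∎

*Proof of Proposition 5.* Write $G=B_1$, where $(B_t)$ is Brownian motion in $\mathbb R^{N\times k}$. Let $(Q_t)$ be its transition semigroup, and define
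$$\mu_t(\varphi)=(Q_{1-t}F_\varphi)(B_t),\qquad D_t(\varphi)=(Q_{1-t}\nabla F_\varphi)(B_t).$$
Each $\mu_t$ is a positive measure on the sphere, and $\mu_0=W\sigma$. By Itô's formula, $\mu_t(\varphi)$ is a continuous martingale with quadratic variation $\int_0^t|D_r(\varphi)|^2dr$. By Jensen's inequality and (G),
$$|D_t(\varphi)|^2\le\mu_t(\varphi^2). \tag{10}$$

If $\varphi\perp\mathcal P_j$, Lemma 6 shows that the Hermite expansion of $\nabla F_\varphi$ contains only degrees at least $j$. Conditioning on $B_t$ multiplies the squared $L^2$ norm of the degree-$l$ component by $t^l$, and preserves the orthogonality of the components. Therefore
$$\mathbb E|D_t(\varphi)|^2\le t^j\,\mathbb E|\nabla F_\varphi(G)|^2\le t^jW\|\varphi\|_2^2\qquad(\varphi\perp\mathcal P_j). \tag{11}$$

Put $M=W\sigma(a)$ and $\varphi_v=\mathbf 1_{\mathcal C(v,a)}$. Let $\tau$ be the first time at which $|\mu_t(\varphi_v)-M|=M/2$ for some $v\in\mathcal N$, with $\tau=1$ if there is no such time. Every cap of radius $a-\delta$ lies in some $\mathcal C(v,a)$ with $v\in\mathcal N$. Hence, for $t\le\tau$,
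$$\mu_t(\mathcal C(u,a-\delta))\le2\kappa W\sigma(a-\delta)\qquad\text{for all }u. \tag{12}$$

Fix $v\in\mathcal N$. Let $j=j(t)=\lceil L/(1-t)\rceil$, and let $\psi_t$ be the orthogonal projection of $\varphi_v$ onto $\mathcal P_j$. We bound the quadratic variation of $\mu_t(\varphi_v)$ up to time $\tau$ in three parts.

*High frequencies.* Put $R_v=\int_0^1|D_t(\varphi_v-\psi_t)|^2dt$. Since $t^{j(t)}\le e^{-L}$, (11) gives $\mathbb ER_v\le e^{-L}M$. Thus $R_v\le aM$ except with probability at most $e^{-L}/a$.

*Low frequencies.* Suppose that $t\le\tau$ and $1-t\ge8aL$. Then $j\le2L/(1-t)\le1/(4a)$. The reproducing kernel of $\mathcal P_j$ has constant diagonal value
$$\dim\mathcal P_j\le2\binom{j+k-1}{k-1}\le2(2j)^{k-1}.$$
By (3),
$$\|\psi_t\|_2^2\le\sigma(a)^2\dim\mathcal P_j\le(2ja)^{k-1}\sigma(a)\le2ja\,\sigma(a).$$
Apply Lemma 7 to $\psi_t^2\in\mathcal P_{2j}$, using (12). With (10), this gives
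$$|D_t(\psi_t)|^2\le4\kappa W\|\psi_t\|_2^2\le\frac{16\kappa aLM}{1-t}.$$

*The final time interval.* If $t\le\tau$ and $1-t<8aL$, we simply use $|D_t(\varphi_v)|^2\le\mu_t(\varphi_v)\le2M$.

Integrating these bounds, we find that on the event $\{R_v\le aM\}$,
$$\int_0^\tau|D_t(\varphi_v)|^2dt\le V:=C\kappa\,aLM\log(5/a).$$
By the exponential martingale inequality, the probability that a continuous martingale moves by $M/2$ while its quadratic variation is at most $V$ is at most $2e^{-M^2/(8V)}$. A union bound over $v\in\mathcal N$ completes the proof. ∎

## 5. Distortion at most 2: the projection model

Assume $s\ge1/2$. By (4), $k\le8\Lambda$, and so $\log n\le2\Lambda$.

Every ellipsoid in $\mathbb R^n$ has a central section of dimension $N=\lceil n/2\rceil$ that is a Euclidean ball [3]. Apply this to the John ellipsoid of $K\cap(-K)$. After restricting to that section and dilating $K$, we may work in $\mathbb R^N$ and assume
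$$|x|\le\max\{\|x\|,\|-x\|\}\le\sqrt n\,|x|. \tag{13}$$

We treat the two gauges $\|\cdot\|_{(1)}=\|\cdot\|$ and $\|\cdot\|_{(2)}=|\cdot|$ together. Both satisfy (13). For $t=(t_1,t_2)\in\mathbb R^2$, put
$$\Psi_i(Y)=\int\big(e^{-t_i}\|Y\theta\|_{(i)}\big)^p\,d\sigma(\theta),\qquad\Psi=\Psi_1+\Psi_2.$$
Define
$$A(X)=\operatorname*{argmin}_{Y\in\mathbb R^{N\times k}}\Big\{\tfrac12|Y-X|^2+\Psi(Y)\Big\},\qquad w_i(X,\theta)=\big(e^{-t_i}\|A(X)\theta\|_{(i)}\big)^p. \tag{14}$$

**Lemma 8.** Both $w_1$ and $w_2$ satisfy the assumptions of Section 4.

*Proof.* The minimizer is the unique solution of $A+\nabla\Psi(A)=X$. Hence $A$ is $C^1$, with derivative $(I+H)^{-1}$, where $H=\nabla^2\Psi(A)\succeq0$. Also $A(X)=0$ exactly when $X=0$, and $|A(X)|\le|X|$. This gives continuity, polynomial growth and $W>0$. Since $\Psi(YU)=\Psi(Y)$, uniqueness gives $A(XU)=A(X)U$, and (E) follows.

To prove (G), fix $i$ and $\varphi$. Let $V$ be the gradient at $Y=A(X)$ of
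$$Y\mapsto\int\varphi(\theta)\big(e^{-t_i}\|Y\theta\|_{(i)}\big)^p\,d\sigma(\theta).$$
Then $Z:=\nabla F_\varphi(X)=(I+H)^{-1}V$.

For each $\theta$, the function $u(r)=(e^{-t_i}\|(A+rZ)\theta\|_{(i)})^p$ is the $p$-th power of a nonnegative convex function. Thus $(u')^2\le\frac p{p-1}uu''\le2uu''$. By Cauchy–Schwarz and $\nabla^2\Psi_i(A)\preceq H$,
$$\langle V,Z\rangle^2\le2F_{\varphi^2}(X)\langle HZ,Z\rangle.$$
On the other hand,
$$\langle V,Z\rangle^2=\big(|Z|^2+\langle HZ,Z\rangle\big)^2\ge4|Z|^2\langle HZ,Z\rangle.$$
If $\langle HZ,Z\rangle>0$, then (G) follows. Otherwise the two displays force $Z=0$. ∎

Next we choose the scales so that both constraints carry substantial mass. This step is analogous to the balancing scales of [7].

**Lemma 9.** There is $t\in\mathbb R^2$ such that, for $i=1,2$,
$$p\,\mathbb E\Psi_i(A(G))=\lambda:=\frac{Nk}{100\log n}.$$

*Proof.* Let $\Phi(t)\ge0$ be the expectation of the minimum value in (14) at $X=G$. Comparison with $Y=0$ gives $\Psi_i(A(G))\le|G|^2/2$. The derivative of the minimum value with respect to $t_i$ is $-p\Psi_i(A(G))$. By dominated convergence,
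$$\partial_i\Phi=-p\,\mathbb E\Psi_i(A(G)).$$
It therefore suffices to show that $J(t)=\Phi(t)+\lambda(t_1+t_2)$ has an interior minimum on $[-\log n,\infty)^2$. Note that $J\to\infty$ at infinity in this quadrant.

Suppose that $t_i=-\log n$ for some $i$. By (13), $\int\|Y\theta\|_{(i)}^2d\sigma\ge|Y|^2/(2k)$. Hence $(n|A(G)|/\sqrt{2k})^p\le|G|^2/2$, which implies $|A(G)|\le(1+|G|)/m$. Consequently
$$\Phi(t)\ge\mathbb E\big[\tfrac12|G|^2-|A(G)||G|\big]\ge Nk/4.$$
Thus $J\ge0.23\,Nk$ on the boundary of the quadrant.

At $t_1=t_2=3\log n$, compare with $Y=G\mathbf 1_{\{|G|\le n^2\}}$. By (13),
$$\Phi(t)\le2+\frac{\mathbb E|G|^4}{2n^4}\le4.$$
So $J(t)\le4+0.06\,Nk<0.23\,Nk$, and the minimum is interior. ∎

Fix this $t$ and put $A=A(G)$. Both $w_1$ and $w_2$ have mean
$$W=\frac\lambda p\ge\frac{cn\sin^2\alpha}{\Lambda^4}.$$
Apply Proposition 5 to each of them, with
$$a=\alpha-3\Delta,\qquad\delta=\Delta,\qquad L=\Lambda^{5/4}.$$
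By (6), we may take $\kappa=C$. Since $k\le8\Lambda$ and $\sin^k\alpha\ge1/m$, we may choose the net so that
$$|\mathcal N|\le(4/\Delta)^k\le e^{C\Lambda\log\Lambda}.$$
Moreover $a\asymp\sin\alpha\ge m^{-1/2}$, so $\log(5/a)\le\Lambda$. By (6),
$$\frac{W\sigma(a)}{aL\log(5/a)}\ \ge\ c\cdot\frac{n\sin^2\alpha}{\Lambda^4}\cdot\frac{\Lambda^{15/2}}{m\sin\alpha}\cdot\frac1{\Lambda^{9/4}\sin\alpha}\ =\ ck\Lambda^{5/4}.$$
The two exceptional probabilities therefore sum to less than $1/4$.

By Markov's inequality, with probability at least $1/2$ we have $\Psi_i(A)\le4W$ for both $i$. Fix an outcome for which this bound and both conclusions of Proposition 5 hold.

Every cap of radius $\alpha-2\Delta$ contains some $\mathcal C(v,a)$ with $v\in\mathcal N$. Its normalized $w_i$-mass is thus at least $\sigma(a)/8\ge e^{-2\Lambda}$. Hence both $\theta\mapsto\|A\theta\|$ and $\theta\mapsto|A\theta|$ are spread.

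Apply Lemma 4(a) to $|A\theta|/s_{\max}$, in the cap centered at a singular vector for $s_{\min}$. This gives
$$(1-\eta)^2s_{\max}^2\le s_{\min}^2\cos^2\alpha+s_{\max}^2\sin^2\alpha.$$
Since $\cos\alpha\ge1/2$, it follows that $s_{\min}^2\ge(1-8\eta)s_{\max}^2$. This proves (8) when $s\ge1/2$.

## 6. Distortion greater than 2

Assume $s<1/2$, so that $\sin^2\alpha\ge3/4$. For $A\in\mathbb R^{n\times k}$, $t\in\mathbb R$ and Borel $S\subset S^{k-1}$, put
$$\mu_A(S)=\int_S\big(e^{-t}\|A\theta\|\big)^p\,d\sigma(\theta),\qquad\Psi(A)=\mu_A(S^{k-1}).$$
Let $A$ be random, with density proportional to $\exp(-|A|^2/2-\Psi(A))$. Its law is invariant under $A\mapsto AU$ for $U\in O(k)$.

Integration by parts and homogeneity give
$$\mathbb E|A|^2+p\,\mathbb E\Psi(A)=nk.$$
The first term is continuous in $t$. It tends to $nk$ as $t\to\infty$, and to $0$ as $t\to-\infty$. Choose $t$ so that it equals $nk/2$. Then
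$$W:=\mathbb E\Psi(A)=\frac{nk}{2p}\ge\frac{cn}{\Lambda^3}.$$

**Singular values.** The law of $A$ is log-concave relative to the standard Gaussian measure, so it satisfies the Gaussian concentration and Poincaré inequalities [6]. For a unit vector $\theta$, the function $|A\theta|$ is 1-Lipschitz in $A$, and $\mathbb E|A\theta|^2=n/2$. Hence
$$\mathbb P\Big(\big||A\theta|-\sqrt{n/2}\big|>1+x\Big)\le2e^{-x^2/2}.$$
Take $x=5\sqrt k$ and a Euclidean $1/4$-net of at most $9^k$ points. With probability at least $0.9$, we get $\|A^TA-\frac n2I\|_{\rm op}\le C\sqrt{nk}$. On this event,
$$s_{\min}/s_{\max}\ge1-Cm^{-1/2}\ge1-9\eta. \tag{15}$$

**Most caps have large mass.** Fix $S$. For $h>0$, let
$$Z(h)=\int\exp\Big(-\tfrac12|Y|^2-\mu_Y(S^c)-h^{1-p}\mu_Y(S)\Big)\,dY.$$
The function $(Y,h)\mapsto h^{1-p}\|Y\theta\|^p=h\|Y\theta/h\|^p$ is jointly convex. By Prékopa's theorem, $\log Z$ is concave. By rotation invariance, $(\log Z)'(1)=(p-1)W\sigma(S)$.

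Take $h=2^{-1/(p-1)}$, for which $(p-1)(1-h)\ge1/2$. Then
$$\mathbb Ee^{-\mu_A(S)}=Z(h)/Z(1)\le e^{-W\sigma(S)/2},$$
and therefore
$$\mathbb P\big(\mu_A(S)\le W\sigma(S)/4\big)\le e^{-W\sigma(S)/4}. \tag{16}$$

Put $a=\alpha-3\Delta$, and call $v$ *bad* if $\mu_A(\mathcal C(v,a))\le W\sigma(a)/4$. By (6), $W\sigma(a)\ge ck\Lambda^{9/2}$. By (16), Fubini's theorem and Markov's inequality, the bad set has measure at most $e^{-k\Lambda}$ with probability at least $0.9$. Also $\Psi(A)\le10W$ with probability at least $0.9$.

Fix $A$ satisfying these two bounds and (15), and put $\nu=\mu_A/\Psi(A)$.

**All slightly larger caps have large mass.** We average over nearby centers, in the spirit of the PAC-Bayesian method [1]. Fix $u\in S^{k-1}$, put $\rho=\Lambda^{-2}$, and let $v$ be uniform in $\mathcal C(u,\rho)$. By (3), $\sigma(\rho)\ge2e^{-k\Lambda}$. So $v$ is bad with probability at most $1/2$, and
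$$\mathbb E_v\,\nu(\mathcal C(v,a))\ge\sigma(a)/80. \tag{17}$$

Write $v=u\cos r+\xi\sin r$, where $0\le r\le\rho$ and $\xi$ is uniform on the unit sphere of $u^\perp$. If $\theta\notin\mathcal C(u,a+\Delta)$, then
$$\langle\theta,v\rangle\le\cos(a+\Delta)+\rho|\langle\theta,\xi\rangle|.$$
Since $\sin a\ge1/2$, we have $\cos a-\cos(a+\Delta)\ge\Delta/2$. Thus, for such $\theta$,
$$\mathbb P_v\big(\theta\in\mathcal C(v,a)\big)\le\mathbb P\Big(|\langle\theta,\xi\rangle|\ge\frac{\Delta}{2\rho}\Big)\le2e^{-ck\Delta^2/\rho^2}\le2e^{-c'\Lambda^3}.$$
Integrating with respect to $\nu$, and using (17) and (6), we obtain
$$\nu(\mathcal C(u,\alpha-2\Delta))\ge\sigma(a)/80-2e^{-c'\Lambda^3}\ge e^{-2\Lambda}.$$
So $\theta\mapsto\|A\theta\|$ is spread. Together with (15), this proves (8) and completes the proof of the upper bound in Theorem 1. ∎

## 7. The cube, and the corollaries

*Proof of the lower bound in Theorem 1.* Suppose that $\mathcal E\subset[-1,1]^n\cap E\subset d\,\mathcal E$, where $\mathcal E$ is a centered ellipsoid in a $k$-dimensional subspace $E$. In this section put $s=1/d$. Identifying $\mathcal E$ with the unit ball of $\mathbb R^k$, we obtain vectors $a_1,\dots,a_n$ such that
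$$|a_i|\le1,\qquad\max_i|\langle a_i,x\rangle|\ge s|x|\quad\text{for all }x\in\mathbb R^k.$$
Thus $2n$ caps of radius $\arccos s$ cover the sphere. By (3), $(1-s^2)^{(k-1)/2}\ge1/n$. This proves the claim when $k\le\Lambda^2$.

Suppose now that $k>\Lambda^2$. Let $g$ be a standard Gaussian vector in $\mathbb R^k$. Put $r=(1-1/\Lambda)s\sqrt k$ and $q=\mathbb P(|g_1|>r)\le e^{-r^2/2}$. Šidák's lemma says that the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. With the standard lower tail bound for $\chi^2_k$, it gives
$$(1-q)^n\le\mathbb P\big(\max_i|\langle a_i,g\rangle|\le r\big)\le\mathbb P\big(|g|\le(1-1/\Lambda)\sqrt k\big)\le e^{-k/(4\Lambda^2)}.$$
Hence $q\ge1/(8m\Lambda^2)$, and so
$$ks^2/2\le(1-1/\Lambda)^{-2}\log(8m\Lambda^2)\le\log(m\Lambda^2)+C.$$
Since $k>\Lambda^2$, this implies $s^2\le1/2$ and $ks^4\le C$. Therefore
$$(1-s^2)^{(k-1)/2}\ge e^{-k(s^2+s^4)/2}\ge\frac c{m\Lambda^2}.\qquad∎$$

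*Proof of Corollary 2.* We have $1-(1+\varepsilon)^{-2}=q_\varepsilon^{-2}$. By Theorem 1, it suffices that $m\ge m_0$ and $m/\log^8m\ge q_\varepsilon^k$. Both conditions hold if $m\ge Cq_\varepsilon^k\log^8(eq_\varepsilon^k)$. For $\varepsilon<1/2$ we have $q_\varepsilon\le2/\sqrt\varepsilon$, and the powers of $k$ are absorbed into $C^{k/2}$. ∎

*Proof of Corollary 3.* Taking logarithms in Theorem 1 gives
$$\frac2k\big(\Lambda-8\log\Lambda\big)\le-\log\big(1-D(n,k)^{-2}\big)\le\frac2{k-1}\big(\Lambda+2\log\Lambda+C\big).$$
This proves the first formula. If $k/\log n\to\infty$, both sides tend to zero, so the middle term equals $(1+o(1))D(n,k)^{-2}$. This proves the second formula.

The upper bound applies to every normed space, and the lower bound applies to $\ell_\infty^n$ with arbitrary ellipsoids. The Banach–Mazur statement follows. ∎

## References

1. O. Catoni, *PAC-Bayesian Supervised Classification*, IMS Lecture Notes Monogr. Ser. 56, 2007.
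2. S. Chatterjee, A new perspective on least squares under convex constraint, *Ann. Statist.* 42 (2014).
3. A. Dvoretzky, Some results on convex bodies and Banach spaces, *Proc. Internat. Sympos. Linear Spaces (Jerusalem, 1960)*, 123–160.
4. Y. Gordon, O. Guédon and M. Meyer, An isomorphic Dvoretzky's theorem for convex bodies, *Studia Math.* 127 (1998).
5. Y. Gordon, A. Litvak, A. Pajor and N. Tomczak-Jaegermann, Random $\varepsilon$-nets and embeddings in $\ell_\infty^N$, *Studia Math.* 178 (2007).
6. M. Ledoux, *The Concentration of Measure Phenomenon*, Amer. Math. Soc., 2001.
7. B. Klartag and S. Moshe, A polynomial bound in Dvoretzky's theorem, arXiv:2610.03204.
8. A. Litvak and N. Tomczak-Jaegermann, Random aspects of high-dimensional convex bodies, *Geometric Aspects of Functional Analysis*, Lecture Notes in Math. 1745, 2000.
9. V. Milman, A new proof of A. Dvoretzky's theorem on cross-sections of convex bodies, *Funct. Anal. Appl.* 5 (1971).
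10. V. Milman, A few observations on the connections between local theory and some other fields, *Geometric Aspects of Functional Analysis*, Lecture Notes in Math. 1317, 1988.
11. V. Milman and G. Schechtman, An "isomorphic" version of Dvoretzky's theorem, II, *Convex Geometric Analysis*, MSRI Publ. 34.
12. G. Paouris and P. Valettas, Dichotomies, structure, and concentration in normed spaces, *Adv. Math.* 332 (2018).
13. T. Rothvoss, Constructive discrepancy minimization for convex sets, *SIAM J. Comput.* 46 (2017).
14. P. Valettas, On the tightness of Gaussian concentration for convex functions, arXiv:1706.09446.
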